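\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Law}{Law}

\title{Rough Containers and the Ergodic Hypothesis\thanks{Mathematics Subject Classification: 37A60; 37C83; 82C05. Keywords: ergodic hypothesis, Lennard-Jones gas, rough billiards, Bernoulli flow}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $N$ particles which reflect specularly from the wall of a bounded container in $\R^d$, $d\ge2$, and interact through an analytic pair potential with a repulsive core, such as the Lennard-Jones potential. We prove that an arbitrarily small $C^1$ deformation of the container makes this Hamiltonian system Bernoulli on every connected component of the energy surface. One deformation serves for all $N$ and almost all energies. In a $C^1$-generic container the system is ergodic and weakly mixing on these components. Nothing is assumed about the density. The proof first treats walls with a slightly random reflection law, and then replaces the randomness, in infinitely many stages, by fixed microscopic grooves.
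\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

\subsubsection{The ergodic hypothesis}

Statistical mechanics replaces the time averages of an isolated gas by averages over its energy surface. Boltzmann's ergodic hypothesis asserts that the two agree. For gases of many particles, the known proofs require hard cores. Hard balls on a flat torus are ergodic, by a program which Sinai began and Sim\'anyi completed (see the survey \cite{SimSurvey}). In the presence of walls, ergodicity was proved for two balls in a box \cite{SimBox}, and for any number of balls in certain specially shaped tables \cite{BLPS}.

Molecules interact through smooth forces, and for these most of the evidence is negative. A generic smooth Hamiltonian system is not ergodic \cite{MM}. Two particles on a two-dimensional torus are ergodic for some special potentials \cite{DL}, but have elliptic islands for others \cite{Don}. Rom-Kedar and Turaev \cite{RKT} prove that any number of repelling particles, held by a smooth confining potential from a broad class, fail to be ergodic at high energy. We know of no container in which three or more Lennard-Jones particles had been shown to be ergodic.

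\subsubsection{Model and main results: informal description}

We keep the interaction fixed and vary only the shape of the container. The particles obey Newton's equations and bounce elastically from a motionless wall. Thus the system is deterministic, reversible and isolated.

Given any container, we move its wall and tilt its normals by as little as we please, and obtain a container in which the gas is Bernoulli (Theorem \ref{thm_bern}). On each component of the energy surface, time averages then equal microcanonical averages, and every absolutely continuous ensemble converges weakly to equilibrium. Ergodicity and weak mixing hold for typical containers, in the sense of Baire (Theorem \ref{thm_gen}).

The results include energies at which the particles form a nearly harmonic crystal. Such a crystal may have many invariant tori in empty space. In a container, its center of mass drifts until it meets the wall, and the wall is the source of ergodicity.

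\subsubsection{Organization of the paper}

Earlier work on rough walls is reviewed in \S\ref{ssec_rough}, and the results are stated in \S\ref{ssec_model}. In \S\ref{sec_groove} we construct the random reflection law which we use. Basic facts about the dynamics are collected in \S\ref{sec_elem}, and the main results are proved in \S\ref{sec_proofs}.

\subsection{Rough billiards}\label{ssec_rough}

When the features of a mirror shrink to zero, specular reflection can converge to a random reflection law. The possible limits were characterized by Plakhov \cite{Pla} and by Angel, Burdzy and Sheffield \cite{ABS}. Rudzis \cite{Rud} extended the theory to a rough disk colliding with a rough wall. Ergodic properties of one body subject to such random laws are studied in \cite{CPSV,Fer,Rud2}. For interacting particles with stochastic walls, Goldstein, Kipnis and Ianiro \cite{GKI} obtained a unique stationary state for a class of repulsive forces. In these ergodic theorems the wall supplies fresh randomness at each collision. We use random walls as intermediate objects, in order to reach a wall which supplies none.

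Generic ergodicity by approximation goes back to Oxtoby and Ulam \cite{OU}. For one particle in the plane, a typical polygon is ergodic \cite{KMS} and weakly mixing \cite{CF}, and a typical $C^1$ table is weakly mixing \cite[Theorem 5.4]{Tro}. The last result is the closest predecessor of Theorem \ref{thm_gen}.

Our proofs borrow several ideas. Triangular grooves, and the passage to a random law by zooming in on the wall, are standard in rough billiards; see \cite{Fer,Rud}. Commutators are used in \cite{EPR} to carry boundary noise through an interacting system. The use of recurrence to pass from two-sided to forward accessibility comes from control theory \cite{AS}.

\subsection{Gas and container model}\label{ssec_model}

\subsubsection{Containers}

Fix $d\ge2$ and a closed ball $\mathbb B\subset\R^d$. Give $C^1(\mathbb B)$ the norm $\|F\|=\max(\sup|F|,\sup|\nabla F|)$. Let $\mathcal F$ be the open set of functions $F$ which are negative on $\partial\mathbb B$ and satisfy $\nabla F\ne0$ wherever $F=0$. The \textit{container} defined by $F$ is $\Omega_F=\{F>0\}$, and its boundary is the \textit{wall}. For $\mathbb B$ large enough, any given bounded domain with $C^1$ boundary has this form.

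\subsubsection{Phase space and dynamics}

We fix a pair potential $\phi$ such that:
\begin{enumerate}
\item[P1.] $\phi$ is real-analytic and bounded below on $(0,\infty)$.
\item[P2.] $\phi(r)\to+\infty$ as $r\to0$.
\end{enumerate}
Examples are $r^{-12}-r^{-6}$, the inverse powers $r^{-s}$ with $s>0$, and $e^{-r}/r$. For $N$ particles of unit mass, put
\[
V(x)=\sum_{i<k}\phi(|x_i-x_k|),\qquad P=\sum_i v_i .
\]
By \textit{free motion} we mean the solution of $\ddot x=-\nabla V(x)$ with no wall present. It exists for all time, is analytic, and conserves $P$. For an energy $E$, let
\[
\mathcal E=\{(x,v):\tfrac12|v|^2+V(x)=E,\ v\ne0\},\qquad
M_F=\{x\in\Omega_F^N:V(x)<E\}.
\]
The \textit{energy surface} $X_F$ is the part of $\mathcal E$ over $M_F$. The microcanonical measure is
\[
d\mu=c\,(E-V(x))^{dN/2-1}\,dx\,d\hat v,\qquad \hat v=v/|v|.
\]
We choose $c$ so that the part of $\mathcal E$ over $\mathbb B^N$ has measure one. Thus $\mu$ does not depend on $F$.

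The \textit{gas flow} on $X_F$ consists of free motion and specular reflection of any particle which reaches the wall. It is defined almost everywhere and preserves $\mu$ (Proposition \ref{prop_basic}). Each connected component of $X_F$ is invariant, so the components must be considered separately.

\subsubsection{Main results}

Let $\gamma$ be any Borel probability measure on $\R$. For example, $\gamma$ may dominate Lebesgue measure and also charge each of countably many prescribed energies.

\begin{theorem}\label{thm_bern}
There is a dense set of $F\in\mathcal F$ with the following property. For every $N\ge1$ and $\gamma$-almost every $E$, the gas flow is Bernoulli on each connected component of $X_F$.
\end{theorem}

Here Bernoulli means that the time-one map is isomorphic to a Bernoulli shift, possibly of infinite entropy. In particular, the flow is ergodic and mixing.

\begin{theorem}\label{thm_gen}
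There is a residual set of $F\in\mathcal F$ with the following property. For every $N\ge1$ and $\gamma$-almost every $E$, the gas flow is ergodic and weakly mixing on each connected component of $X_F$.
\end{theorem}

\begin{remark}
Neither theorem holds in the $C^\infty$ topology, even for $N=1$ and $d=2$, because of Lazutkin's caustics \cite{Laz}. Our proof gives no H\"older modulus for the normals and no rate of mixing. It does not cover hard balls or forces of finite range.
\end{remark}

\subsubsection{Outline of proof of main results}

We study pairs $(F,\eta)$, where $\eta$ is the size of a random perturbation of the reflection law.

\textit{Step 1.} Let $\eta>0$, and cover the wall with shallow but sharply curved scallops. A particle can skim along a scallop in any direction, and the forces which it exerts from different wall points steer all the other particles. We deduce that the random gas forgets its initial state (Lemma \ref{lem_scallop}).

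\textit{Step 2.} Cut fixed grooves of slope about $\eta$ into the wall, and lower the noise to $\eta'\ll\eta$. If the grooves are fine enough, the remaining noise makes it unpredictable which groove is struck next. From the second collision on, the grooves therefore imitate the noise which was removed (Lemma \ref{lem_zoom}).

\textit{Step 3.} Alternate the two operations, so that $\eta\to0$. In the limit the exact state determines the future. However, the bounds on prediction from \textit{coarse} observations of the past survive, and these are what Ornstein's criterion requires.

\section{Reflection from Triangular Grooves}\label{sec_groove}

Let $\zeta(u)=\operatorname{dist}(u,\mathbb Z)$. Fix $p\in\R^d$ and $0\le\eta<|p|$. Let $\beta$ and $\theta$ be independent and uniform in the unit ball of $\R^d$ and in $\R/\mathbb Z$, respectively. Put $b=\eta\beta$ and
\begin{equation}\label{eq_groove}
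H=\{\xi\in\R^d:\ p\cdot\xi+1+\zeta(b\cdot\xi+\theta)>0\}.
\end{equation}
The facets of $\partial H$ have normals $p\pm b$. Start a billiard particle at the origin with a unit direction $\omega$ such that $\omega\cdot p<0$. Let $\mathbb K_{p,\eta}(\omega,\cdot)$ be the law of its direction when it returns to $p^\perp$. For $\eta=0$ this is specular reflection. We call $|\omega\cdot p|\,d\omega$ the \textit{cosine measure} on either hemisphere.

\begin{lemma}\label{lem_kernel}
(i) For each $(p,\eta,\omega)$ and almost every $(\beta,\theta)$, the particle reflects once or twice, transversally and at smooth points. The exit direction is then continuous at $(p,\eta,\omega)$.

(ii) $\mathbb K_{p,\eta}$ carries the incoming cosine measure to the outgoing one.

(iii) If $\eta>0$, every $\mathbb K_{p,\eta}(\omega,\cdot)$ is absolutely continuous.

(iv) Let $\eta>0$. If measurable functions satisfy $g^-(\omega)=g^+(\omega')$ for almost every $\omega$ and $\mathbb K_{p,\eta}(\omega,\cdot)$-almost every $\omega'$, then they equal the same constant almost everywhere.
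\end{lemma}

\begin{proof}
If $\eta=0$ and $2\theta\ne0$, then $\zeta(b\cdot\xi+\theta)$ is affine on any given bounded set for all small $b$, and (i) and (ii) follow. Let $\eta>0$, and discard the null event that $b$ is parallel to $p$.

Below the plane $p\cdot\xi=-1$, the set $H$ is a union of triangular prisms. Their bottom angles are obtuse, because $|b|<|p|$. A particle entering a prism therefore leaves after at most two reflections. Changing $\theta$ translates $H$ along $p^\perp$, so the edges are missed for almost every $\theta$. This proves (i).

Modulo a lattice of translations preserving $H$, the region between $p^\perp$ and $\partial H$ is compact. Close it with a mirror along $p^\perp$. The billiard map preserves the finite measure given by area times the cosine of the angle with the normal. Hence so does the first return map to $p^\perp$. A uniform $\theta$ amounts to a uniform entry point, and (ii) follows.

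Let $R_\pm$ be the reflections with normals $p\pm b$. The exit direction is $R_\pm\omega$ or $R_\mp R_\pm\omega$, and each of these is analytic in $b$. Write $n=p/|p|$. The derivatives at $b=0$ in a direction $\delta\perp n$ are nonzero multiples of
\[
(n\cdot\omega)\delta+(\delta\cdot\omega)n\qquad\text{or}\qquad(n\cdot\omega)\delta-(\delta\cdot\omega)n .
\]
They have rank $d-1$. All four maps are thus submersions almost everywhere, which proves (iii).

For small $b$, locally uniformly in $\omega$, there is a single reflection, and each kind of facet is hit with positive probability. So in (iv) we have $g^-(\omega)=g^+(\omega')$ for Lebesgue-almost every pair near the graph of specular reflection. Both functions are then locally constant, and the hemispheres are connected.
\end{proof}

We also need grooves whose facets are themselves noisy. Let $\eta,\eta'>0$ and $\eta+\eta'<|p|$. The \textit{compound law} is obtained by using $\mathbb K_{p\pm b,\eta'}$, with independent random variables, at each reflection from a facet of $H$.

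\begin{lemma}\label{lem_compound}
For almost every $(\omega,\beta,\theta)$, the passage almost surely ends after finitely many transversal reflections at smooth points. Given $(\omega,\beta,\theta)$, the exit direction has an absolutely continuous law. The compound law preserves the cosine measure. As $\eta'\to0$, the passage converges almost surely to the specular one, also when $p$ and $\omega$ vary along convergent sequences.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_kernel}(ii), the random billiard in the compact region above preserves the same finite measure. Poincar\'e recurrence and passage to the first return give the first and third statements. The exit direction is one of countably many outgoing directions, each absolutely continuous by (iii). The last statement follows from (i), applied to the groove and to each of its one or two reflections.
\end{proof}

\section{Elementary Properties of the Gas}\label{sec_elem}

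\subsection{The gas with a noisy wall}

A \textit{wall state} is a point of $\mathcal E$ with one particle $i$ on the wall, $v_i$ not tangent to the wall, and all other particles in $\Omega_F$. It is either incoming or outgoing. A \textit{flight} is an arc of free motion which joins two wall states and whose interior lies in $\Omega_F^N$. A \textit{contact} is a tuple
\[
q=\big(t,\ i,\ y,\ (x_k,v_k)_{k\ne i}\big),\qquad y=x_i\in\partial\Omega_F,
\]
obtained from a time and a wall state by forgetting the direction $\omega=v_i/|v_i|$. The speed $|v_i|>0$ is determined by $q$ and $E$.

Call $(F,\eta)$ \textit{admissible} if $F\in\mathcal F$ and $0\le2\eta<|\nabla F|$ on the wall. The \textit{system $(F,\eta)$} is the Markov process $Z_t$ on $X_F$ which follows free motion, except that a particle reaching the wall at $y$ keeps its speed and takes a new direction from $\mathbb K_{\nabla F(y),\eta}$. The $m$th collision uses an independent pair $(\beta_m,\theta_m)$. The system $(F,0)$ is the gas flow. The \textit{compound system} $(F,\eta,\eta')$ is defined in the same way from the compound law.

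\begin{proposition}\label{prop_basic}
These processes are almost surely defined for all time from $\mu$-almost every state, and they preserve $\mu$. Suppose $(F_n,\eta_n)\to(F,\eta)$, and use the same initial state and random variables for all $n$. Then almost surely the states converge at every time which is not a collision time of the limit. The same holds for $(F,\eta,\eta')$ and $(F,\eta)$ as $\eta'\to0$.
\end{proposition}

\begin{proof}
Almost every state has $P\ne0$, so its free trajectory leaves $\Omega_F^N$ in both time directions. Project the hypersurface $\{x_i\in\partial\Omega_F\}$ along the free flow onto a local cross-section. This is a $C^1$ map between manifolds of equal dimension. By Sard's theorem, almost every free trajectory meets these hypersurfaces only transversally. It also meets them one at a time, since their intersections have codimension two.

Thus $X_F$ is, up to a null set, a union of flights, and $\mu$ is the product of time with the flux measure on wall states. The flux measure is finite, and flights carry outgoing flux to incoming flux. Given the contact, the flux distribution of $\omega$ is the cosine measure, so reflection carries incoming flux to outgoing flux. The successive wall states therefore form a stationary Markov chain, and $Z_t$ is its suspension. By recurrence, the flight times have infinite sum.

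A flight is transversal at its ends, so it depends continuously on its initial state and on $F\in C^1$. The convergence follows by induction on the collisions, using Lemmas \ref{lem_kernel}(i) and \ref{lem_compound}.
\end{proof}

\subsection{Endpoints of flights}

Write $(x(\tau),v(\tau))$ for the free trajectory of $z\in\mathcal E$.

\begin{lemma}\label{lem_sub}
The map $(z,\tau)\mapsto(x_i(0),x(\tau))\in\R^d\times\R^{dN}$ is a submersion wherever $\tau>0$ and $v_i(0)\cdot P\ne0$. If $F$ is smooth, then for every wall point $y$, almost every outgoing wall state with $x_i=y$ begins a flight, and this flight ends at a wall point other than $y$.
\end{lemma}

\begin{proof}
Use $\tau$ and the final state as coordinates. The final configuration can be varied freely, so hold it fixed. Adding $u$ to every velocity changes $x_i(0)$ by $-\tau u$, and this variation is tangent to $\mathcal E$ if $u\perp P$. Increasing $\tau$ moves $x_i(0)$ in the direction $-v_i(0)$. These vectors span $\R^d$.

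It follows that $(z,\tau)\mapsto x(\tau)$ is still a submersion on the slice $x_i(0)=y$. By parametric transversality, almost every trajectory from the slice is transversal, for $\tau>0$, to the hypersurfaces $\{x_k\in\partial\Omega_F\}$. It also misses their pairwise intersections and the sets $\{x_k=y\}$, all of which have codimension at least two.
\end{proof}

Call a smooth $F$ \textit{nonfocal}, for given $N$ and $E$, if the following holds for almost every contact $q$. For every wall point $y'$, the directions $\omega$ whose flight from $(q,\omega)$ ends at $y'$ form a null set.

\begin{lemma}\label{lem_nonfocal}
If $F\in\mathcal F$ is smooth, then $F+a$ is nonfocal for almost every small affine function $a$.
\end{lemma}

\begin{proof}
Fix $i$ and $k$. Let $\partial_\delta$ denote differentiation of the initial velocity $v_i$ in the direction $\delta$. Let $\mathcal A$ be the set of $(z,\tau)$ such that
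\[
\partial_\delta x_k(\tau)\wedge v_k(\tau)=0\quad\text{for all }\delta\perp v_i .
\]
If $k=i$, then $\partial_\delta x_k(\tau)=\tau\delta+O(\tau^2)$. If $k\ne i$, then $\partial_\delta x_k(\tau)=\frac16\tau^3B\delta+O(\tau^4)$, where $B$ is the Hessian of $\phi(|\cdot|)$ at $x_k-x_i$. Since $B\ne0$ almost everywhere, for almost every $z$ one of the wedge products is a nonzero analytic function of $\tau$. Hence $\mathcal A$ is null.

Consider the manifold of triples $(a,z,\tau)$ describing a flight for $F+a$ which is begun by particle $i$ and ended by particle $k$, with $x_i(0)\ne x_k(\tau)$. An affine function takes independent values at two distinct points, so the projection to $(z,\tau)$ is a submersion. By Fubini's theorem and Lemma \ref{lem_sub}, for almost every $a$, almost every flight avoids $\mathcal A$. At such a flight the final wall point has nonzero derivative in $\omega$. Finally, the points of a level set at which the derivative is nonzero form a null set.
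\end{proof}

\section{Proofs of Main Results}\label{sec_proofs}

\subsection{Prediction from the past}\label{ssec_pred}

A \textit{test} is a triple $(N,\ell,K)$, where $K\subset\R^{dN}$ is a connected finite union of closed dyadic cubes of side $2^{-\ell}$ on which $V$ is finite. Fix a test and an energy $E>\max_KV$. Integrals with respect to $\gamma$ are always taken over these energies.

Run the system $(F,\eta)$ in stationarity, and let $\mathbb E$ denote integration over paths, with total mass $\mu(X_F)\le1$. For $m\in\mathbb Z$, let $\alpha_m$ be the dyadic cube of side $2^{-\ell}$ containing $(x,\hat v)$ at time $m$. For laws of words of length $n$, let $\bar d_n$ be the least expected proportion of disagreements over all couplings. For a $\sigma$-algebra $\mathcal G$ which determines $\alpha_0$, define
\[
D_n(\mathcal G)=\inf_\lambda\ \mathbb E\Big[\mathbf 1_K(x(0))\ \bar d_n\big(\Law(\alpha_1,\dots,\alpha_n\mid\mathcal G),\lambda\big)\Big],
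\]
where $\lambda$ ranges over nonrandom laws. By convexity, $D_n$ increases with $\mathcal G$. We use
\[
\mathcal H_L=\sigma(\alpha_{-L},\dots,\alpha_0),\qquad \mathcal G_L=\mathcal H_L\vee\sigma(Z_{-L}).
\]
By the Markov property, adjoining the whole path before time $-L$ to $\mathcal G_L$ does not change the conditional law. Therefore $D_n(\mathcal G_L)$ decreases with $L$, and it dominates $D_n(\mathcal H_{L'})$ for every $L'$. Put
\[
\Delta_n(F,\eta)=\inf_L\int D_n(\mathcal G_L)\,d\gamma,
\]
so that
\begin{equation}\label{eq_dom}
\int D_n(\mathcal H_L)\,d\gamma\le\Delta_n(F,\eta)\qquad\text{for all }L.
\end{equation}

Let $Q_z$ be the law of $(\alpha_{-L},\dots,\alpha_n)$ given $Z_{-L}=z$. Then
\begin{equation}\label{eq_formula}
D_n(\mathcal G_L)=\inf_\lambda\int_{X_F}\Phi_\lambda(Q_z)\,d\mu(z).
\end{equation}
Here $\Phi_\lambda(Q)$ is the sum, over past words $w$ ending over $K$, of $Q(w)\,\bar d_n(Q(\cdot\mid w),\lambda)$. It is Lipschitz in $Q$, uniformly in $\lambda$. The boundaries of the cubes are $\mu$-null. Hence Proposition \ref{prop_basic} shows that $D_n(\mathcal G_L)$, and likewise $D_n(\mathcal H_L)$, is continuous in $(F,\eta)$. In particular, $\Delta_n$ is upper semicontinuous.

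The following two lemmas are proved in \S\ref{ssec_scallop} and \S\ref{ssec_zoom}.

\begin{lemma}\label{lem_scallop}
Let $(F,\eta)$ be admissible, with $\eta>0$ and $K\subset\Omega_F^N$. For every $\epsilon>0$ there are $n$ and $F'$ such that $\|F'-F\|<\epsilon$ and $\Delta_n(F',\eta)<\epsilon$.
\end{lemma}

\begin{lemma}\label{lem_zoom}
Let $(F,\eta)$ be admissible, with $\eta>0$. Let $S$ be a finite positive combination of the functionals $\Delta_n$, for any tests and values of $n$. For every $\epsilon>0$ there is an admissible $(F',\eta')$ such that
\[
\|F'-F\|\le2\eta,\qquad 0<\eta'\le\eta/2,\qquad S(F',\eta')<S(F,\eta)+\epsilon .
\]
\end{lemma}

We use two results of Ornstein \cite{Orn}. A stationary process on a finite alphabet is \textit{very weak Bernoulli} if for every $\epsilon>0$ there is $n$ such that, for all $L$, the mean $\bar d_n$-distance between $\Law(\alpha_1,\dots,\alpha_n\mid\mathcal H_L)$ and $\Law(\alpha_1,\dots,\alpha_n)$ is less than $\epsilon$. First, such a process is isomorphic to a Bernoulli shift. Second, a transformation generated by an increasing sequence of Bernoulli factors is Bernoulli.

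\begin{proof}[Proof of Theorem \ref{thm_bern}]
Let $F_0\in\mathcal F$. Take $\eta_0>0$ so small that $(F,\eta_0)$ is admissible whenever $\|F-F_0\|\le6\eta_0$. List the tests so that each appears infinitely often. Starting from $S_0=0$, we construct pairs $(F_k,\eta_k)$ and functionals $S_k$ with $S_k(F_k,\eta_k)<1$.

Suppose the $k$th test satisfies $K\subset\Omega_{F_{k-1}}^N$. By Lemma \ref{lem_scallop} and upper semicontinuity of $S_{k-1}$, there are $n_k$ and $F'$ with $\|F'-F_{k-1}\|\le\eta_{k-1}$ such that
\[
S_k:=S_{k-1}+2^k\Delta_{n_k}\quad\text{satisfies}\quad S_k(F',\eta_{k-1})<1 .
\]
Here $\Delta_{n_k}$ belongs to the $k$th test. If the inclusion fails, take $S_k=S_{k-1}$ and $F'=F_{k-1}$. In either case, Lemma \ref{lem_zoom} gives $(F_k,\eta_k)$ with
\[
S_k(F_k,\eta_k)<1,\qquad \|F_k-F_{k-1}\|\le3\eta_{k-1},\qquad 0<\eta_k\le\eta_{k-1}/2 .
\]
Thus $(F_k,\eta_k)\to(F,0)$, where $\|F-F_0\|\le6\eta_0$.

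A test with $K\subset\Omega_F^N$ contributes a term at infinitely many stages $m$. For such $m$ we have $\Delta_{n_m}(F_k,\eta_k)<2^{-m}$ for all $k\ge m$. Apply (\ref{eq_dom}), let $k\to\infty$ with $L$ fixed, and then let $L\to\infty$ by monotone convergence. For the gas flow in $\Omega_F$ we obtain
\[
\int\sup_L D_{n_m}(\mathcal H_L)\,d\gamma\le2^{-m}.
\]
Consequently, for $\gamma$-almost every $E$,
\begin{equation}\label{eq_vwb}
\inf_n\sup_L D_n(\mathcal H_L)=0\quad\text{for every test with }K\subset M_F .
\end{equation}

Fix such an energy, a component $M_0$ of $M_F$, and $\epsilon>0$. For all large $\ell$ there is a test with $K\subset M_0$ such that the states over $K$ make up all but a proportion $\epsilon$ of the component. A past word ending over $K$ can only arise in this component. So (\ref{eq_vwb}) gives $n$ such that, for every $L$, the conditional laws on the component lie within mean distance $2\epsilon$ of some $\lambda$. By convexity, the unconditional law is also within $2\epsilon$ of $\lambda$. The very weak Bernoulli inequality therefore holds with $4\epsilon$, and it passes to coarser partitions.

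Every dyadic partition of the component is thus very weak Bernoulli. These partitions increase and generate, so the time-one map is Bernoulli. Since $\eta_0$ was arbitrarily small, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_gen}]
Fix a test and a dyadic cube $C$ of side $2^{-\ell}$ over $K$. Let $f=\mathbf 1_C-c_E\mathbf 1_K$, with $c_E$ chosen so that $\int f\,d\mu=0$. On the open set $\mathcal U=\{F:K\subset\Omega_F^N\}$, the quantities
\[
W_T(F)=\int\frac1T\sum_{m=1}^T\big|\mathbb E[f(Z_0)f(Z_m)]\big|^2\,d\gamma,
\]
computed for the gas flow, are continuous. The set where $\liminf_TW_T=0$ is a $G_\delta$, and it is dense in $\mathcal U$ by Theorem \ref{thm_bern}.

Remove from $\mathcal F$ the complements of these countably many sets in their respective $\mathcal U$. A residual set remains. For $F$ in it and $\gamma$-almost every $E$, Wiener's lemma shows that every $f$ with $K\subset M_F$ has continuous spectral measure. An eigenfunction of the time-one map is therefore orthogonal to all these $f$. Letting $\ell\to\infty$, we see that it is constant over each $K$, and hence on each component.
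\end{proof}

\subsection{Scalloped walls}\label{ssec_scallop}

Here we prove Lemma \ref{lem_scallop}. We will use Orey's theorem in the following form \cite[Theorem 13.3.4]{MT}. Let $\mathbb P$ be a Markov kernel with invariant probability measure $\nu$, all of whose powers are ergodic. Suppose that for some $n$, the measure $\mathbb P^n(z,\cdot)$ is not singular with respect to $\nu$ for $z$ in a set of positive measure. Then $\mathbb P^n(z,\cdot)\to\nu$ in total variation for $\nu$-almost every $z$. (The hypotheses make the chain irreducible and aperiodic on an absorbing set of full measure.)

\medskip
\textit{Step 1. The walls.} By approximation, we may assume that $F$ is the sum of a polynomial and a function $h(y_1)$ of the first coordinate, where $h$ is smooth and nowhere analytic. Let $\psi_j$ be smooth and 1-periodic, with $|\psi_j|,|\psi_j'|\le1$ and $\psi_j(u)=u(1-u)/2$ on $[1/j,1-1/j]$. Put $\rho=j^{-3}$ and
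\[
F_j(y)=F(y)+j\rho^2\sum_{a=1}^d\psi_j\big((y_a-o_a)/\rho\big).
\]
Then $F_j\to F$ in $C^1$. By averaging over $o$, we can choose it so that the part of $\partial\Omega_F$ within $2\rho/j$ of the hyperplanes $y_a\in o_a+\rho\mathbb Z$ has area $O(1/j)$.

Call a point of $\partial\Omega_{F_j}$ \textit{focusing} if it is farther than $\rho/j$ from these hyperplanes. The wall has moved by $O(j\rho^2)=o(\rho/j)$. So every neighborhood of a point of $\partial\Omega_F$ contains focusing points when $j$ is large. Near a focusing point, $F_j-h(y_1)$ is a polynomial and the Hessian of $F_j$ is at most $(C-j)I$.

By dominated convergence, it suffices to prove for each $E>\max_KV$ that
\begin{equation}\label{eq_goal}
\lim_{j\to\infty}\limsup_{n\to\infty}D_n(\mathcal G_0)=0\qquad\text{for the systems }(F_j,\eta).
\end{equation}
Fix $E$. Call a contact for $F_j$ \textit{good} if $y$ is focusing and $|v_i|^2>j^{-1/2}$. The forces are bounded on $\mathbb B^N\cap\{V<E\}$. Hence, for large $j$, the function $t\mapsto F_j(x_i(t))$ is strictly concave along free motion near any good contact. In Steps 2--4, $j$ is large and fixed.

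\medskip
\textit{Step 2. Short flights.} Near a good contact, parametrize the wall by $y=\iota(u)$, with $u\in\R^{d-1}$. For $w\ne0$ and small $\tau>0$, we seek a direction $\omega$ and a duration $\tau s$ such that
\[
\tau^{-1}\big(x_i(\tau s)-\iota(u)\big)=\tau^{-1}\big(\iota(u+\tau w)-\iota(u)\big).
\]
This equation extends smoothly to $\tau=0$, where it reads $s|v_i|\omega=d\iota(w)$. The implicit function theorem gives a smooth solution $(s,\omega)$. By strict concavity, the resulting arc is a flight. The correspondence between $\omega$ and $\tau w$ is smooth in both directions, so it preserves null sets.

Let $\Theta_{\tau,w}(q)$ be the final contact. This map is smooth up to $\tau=0$, where it is the identity and has $\tau$-derivative
\begin{equation}\label{eq_fields}
Y_w=w\cdot\partial_u+\frac{|d\iota(w)|}{|v_i|}\,Y_0,\qquad
Y_0=\partial_t+\sum_{k\ne i}\big(v_k\cdot\partial_{x_k}-\nabla_kV\cdot\partial_{v_k}\big).
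\end{equation}
The difference of $Y_w$ and $Y_{-w}$ is $2w\cdot\partial_u$, and their sum is a positive multiple of $Y_0$. The field $Y_0$ depends on $y$ only through the force vector
\[
f(y)=\big(\nabla_y\,\phi(|y-x_k|)\big)_{k\ne i}\in\R^{d(N-1)} .
\]

\noindent\textbf{Claim.} \textit{Fix the $x_k$, $k\neq i$. As $y,y'$ range over any open set $W$ of focusing points distinct from the $x_k$, the differences $f(y)-f(y')$ span $\R^{d(N-1)}$.}

\smallskip
First, a nonzero analytic function cannot vanish on $W$. If it did, one of its derivatives, possibly of order zero, would vanish on $W$ and have nonzero gradient at some point of $W$. A piece of $W$ would then be an analytic hypersurface. Being strictly convex, this piece would contain an analytic curve parametrized by $y_1$. The equation $F_j=0$ along the curve would make $h$ analytic on an interval, which is false.

Now suppose that $\sum_k a_k\cdot\nabla_y\phi(|y-x_k|)$ is constant on $W$. It is then constant on the connected set $\R^d\smallsetminus\{x_k:k\ne i\}$. If $a_k\ne0$, let $y$ approach $x_k$ along the direction $a_k$. We find that $\phi'$ is bounded near zero, contrary to P2. This proves the Claim.

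\medskip
\textit{Step 3. Invariant functions.} Call a bounded measurable function $g(t,z)$ \textit{invariant} if $g(t+t',Z_{t'})=g(t,Z_0)$ almost surely, for every $t'\ge0$ and almost every $t$. Such a function is constant along almost every flight, and almost surely has equal values on consecutive flights. By Lemma \ref{lem_kernel}(iv), its boundary values depend only on the contact. We denote them by $g(q)$.

Near a good contact, $g\circ\Theta_{\tau,w}=g$ almost everywhere, for almost every $(\tau,w)$. Hence $Y_wg=0$ in the sense of distributions. By (\ref{eq_fields}), $g$ is locally independent of $y$, and $Y_0g=0$ for every nearby $y$. Subtract these equations for different $y$. The Claim gives $\partial_{v_k}g=0$ for all $k\ne i$. Commuting with $Y_0$ gives $\partial_{x_k}g=0$, and then $\partial_tg=0$.

Thus every invariant function is locally constant on the open set of good contacts. Call two good contacts \textit{equivalent} if every invariant function has the same value at both. Equivalence classes are open. If both ends of a flight are good, they are equivalent.

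\medskip
\textit{Step 4. Loss of memory.} Fix an equivalence class, and let $G_0$ be the set of states whose next contact belongs to it. Let $G$ be the smallest invariant set containing $G_0$, modulo null sets. Let $\mathbb P_t$ be the transition kernel. We show that
\begin{equation}\label{eq_tv}
\mathbb P_n(z,\cdot)\to\mu(\cdot\mid G)\quad\text{in total variation, for almost every }z\in G.
\end{equation}

An invariant function has a constant value on $\R\times G_0$. The states at which it has this value for almost every $t$ form an invariant set, so it is constant on $\R\times G$. If $\mathbb P_m\varphi=\varphi$ with $\varphi$ bounded, then $g(t,\cdot)=\mathbb P_{lm-t}\varphi$, where $lm\ge t$, makes $g(t,Z_t)$ a martingale of constant $L^2$ norm. So $g$ is invariant, and it follows that every $\mathbb P_m$ is ergodic on $G$. It remains to check the nonsingularity in Orey's theorem.

Consider the two-sided stationary chain of wall states, with contacts $q_m$ and outgoing directions $\omega_m$. We identify tangent spaces which differ by a time translation. The flight map $T$, from outgoing to incoming pairs $(q,\omega)$, is a local diffeomorphism. For a subspace $A$ of the tangent space at a contact, let $\widehat A$ be its preimage under the differential of $(q,\omega)\mapsto q$. Thus $\dim\widehat A=\dim A+d-1$. Let $(A_m)$ and $(A_m')$ be the smallest sequences of subspaces at the $q_m$ such that
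\[
dT(\widehat A_m)\subset\widehat A_{m+1},\qquad dT^{-1}(\widehat A'_{m+1})\subset\widehat A'_m\qquad\text{for all }m.
\]
Concretely, $A_m$ is spanned by the derivatives of $q_m$ with respect to the earlier outgoing directions. It depends only on the path before the $m$th collision, while $A'_m$ depends only on the path after it.

The dimensions of these spaces are monotone in $m$ and stationary, hence almost surely constant. Both inclusions are therefore equalities, and minimality gives $A_m=A'_m$. Past and future are independent given the incoming wall state, and also given the outgoing one. So $A_m$ is almost surely a function of either state. By Lemma \ref{lem_kernel}(iv), it is a function $A(q_m)$ of the contact alone.

Apply this to the short flights near a good contact of our class. Almost everywhere,
\[
d\Theta_{\tau,w}\,A(q)=A(\Theta_{\tau,w}q),\qquad \partial_\tau\Theta_{\tau,w}(q)\in A(\Theta_{\tau,w}q).
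\]
Letting $\tau\to0$ in the second relation, we get $Y_w\in A$ almost everywhere. If a smooth field $Y$ lies in $A$ almost everywhere, then by the first relation so does
\[
[Y_w,Y]=\lim_{\tau\to0}\tau^{-1}(\Theta_{\tau,w}^*Y-Y).
\]
Hence $A$ contains the Lie algebra generated by the $Y_w$. By (\ref{eq_fields}), it contains all iterated brackets of the fields $\partial_u$ and $Y_0$.

Fix the $x_k$, and consider the span of the $u$-derivatives of $f$ of positive order. Choose a nearby point where its dimension is locally maximal. Near that point the span is closed under differentiation, so it is constant and contains the differences of $f$. By the Claim it is all of $\R^{d(N-1)}$. Thus, on an open set of contacts of our class, the brackets span the directions $\partial_{v_k}$, then $\partial_{x_k}$, and then $\partial_t$. There $A$ is almost everywhere the whole tangent space.

It follows that for some $l$, with positive probability, a path in $G$ is such that $(\omega_1,\dots,\omega_l)\mapsto(q_l,\omega_l)$ is a submersion. For some fixed $t$, with positive probability, $t$ also lies in the following flight. Then $(\omega_1,\dots,\omega_l)\mapsto Z_t$ is a submersion. Given $Z_0$, these directions have a joint density by Lemma \ref{lem_kernel}(iii). So $\mathbb P_t(z,\cdot)$ has an absolutely continuous part for $z$ in a subset of $G$ of positive measure. Since $\mu$ is invariant, the same holds at all later times. This proves (\ref{eq_tv}).

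\medskip
\textit{Step 5. Joining different scallops.} Let $M_0$ be the component of $M_F$ containing $K$. Let $\Gamma$ be the set of $x\in\partial M_0$ with $V(x)<E$. Call $x\in\Gamma$ \textit{simple} if only one particle is on the wall. For simple $x,x'$, write $x\approx x'$ if they have neighborhoods with the following property: for all large $j$, all good contacts for $F_j$ whose configurations lie in either neighborhood are equivalent. This relation is symmetric. It is transitive, because every such neighborhood contains good contacts for large $j$.

Let $x$ be simple, with $x_i=y$ on the wall. Take a small ball $U$ about $y$ and a small ball $U'$ about $(x_k)_{k\ne i}$. For large $j$, the good contacts over $U'$ with a given focusing point in $U$ form a connected set. Thus, over $U\times U'$, the class of a good contact depends only on its wall point.

By Lemma \ref{lem_sub}, there is a flight for $F$ which starts over $\{y\}\times U'$ and has $v_i\cdot P\ne0$. Take any such flight, and let it end at the configuration $x'$ with wall point $y'$. By the submersion property, any two points of $\R^d$ close to $y$ and $y'$ are the corresponding endpoints of a nearby arc of free motion. If they lie on $\partial\Omega_{F_j}$ and $j$ is large, this arc is a flight for $F_j$, by transversality and $C^1$ convergence. If they are focusing, both ends are good.

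Hence all focusing points in fixed neighborhoods of $y$ and $y'$ give the same class. This shows that $x\approx x'$, and so $x\approx x$. Therefore $\approx$ is an equivalence relation with open classes. It relates the two ends of every flight in $M_0$, since a small perturbation achieves $v_i\cdot P\ne0$.

\medskip
\textit{Step 6. The relation $\approx$ has only one class.} Let $c(x)$ denote the class of $x$. Near any point of $\Gamma$, the set $M_0$ is diffeomorphic to an orthant times a Euclidean space. Each face is locally connected, and any two faces are joined by a short flight across their common corner. So $c$ extends to a locally constant function on all of $\Gamma$.

Let $z$ be a state over $M_0$ with $P\ne0$. Its free trajectory $x(t)$ satisfies $V<E$ at all times. Let $[0,t_e]$ be the maximal interval on which it stays in $\overline{\Omega_F^N}$, and let $J$ be the set of times in this interval at which $x(t)\in\Gamma$. Then $J$ is compact and contains $t_e$.

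We claim that $c(x(t))$ is constant on $J$. Otherwise there is a last time $t_1\in J$ with $c(x(t_1))\ne c(x(t_e))$. By local constancy, some interval $(t_1,t_2]$ is disjoint from $J$. Approximate $x(\cdot)$ by free trajectories which are outside $\overline{\Omega_F^N}$ at time $t_1$, and which meet the wall only transversally and one particle at a time. Each of them eventually contains a flight passing through time $t_2$. The initial times of these flights tend to $t_1$, and their final times accumulate in $J\cap(t_1,t_e]$. This contradicts Step 5.

For states near $z$, the first time of arrival at $\Gamma$ is close to $J$. The value of $c$ at the first arrival is therefore locally constant in $z$. The states over $M_0$ with $P\ne0$ form a connected set, since $P=0$ has codimension $d\ge2$ in each velocity sphere. Every simple configuration is a point of first arrival. Hence $c$ is constant.

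\medskip
\textit{Step 7. Conclusion.} Given $\epsilon>0$, take a compact set of states over $K$, omitting measure less than $\epsilon$, whose free trajectories first reach $\Gamma$ at wall states. Their arrival configurations are covered by finitely many of the neighborhoods of Step 5. By Step 6 and the area estimate of Step 1, all these states, apart from a set of measure $O(1/j)$, first meet the wall of $F_j$ at good contacts of a single class.

Let $G$ be the corresponding set from Step 4, and let $\lambda$ be the stationary law of $(\alpha_1,\dots,\alpha_n)$ on $G$. If two copies of the process can be coupled to agree from time $m$ on with probability $1-\delta$, their word laws are within $\bar d_n$-distance $\delta+m/n$. So (\ref{eq_tv}) gives
\[
\limsup_{n\to\infty}D_n(\mathcal G_0)\le\epsilon+O(1/j).
\]
This proves (\ref{eq_goal}) and Lemma \ref{lem_scallop}. \qed

\subsection{Zooming argument}\label{ssec_zoom}

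Here we prove Lemma \ref{lem_zoom}. By upper semicontinuity of $S$, Lemma \ref{lem_nonfocal} and Fubini's theorem, we may assume after an arbitrarily small change that $F$ is smooth, and nonfocal for every $N$ and $\gamma$-almost every $E$. Fix $0<\eta'\le\eta/2$.

\medskip
\textit{Step 1. A randomly chosen wall.} For small $r$, take a grid of cubes $I$ of side $r$. By averaging over translations, arrange that the part of $\partial\Omega_F$ within $2r^{3/2}$ of their faces has area $O(r^{1/2})$. Call this part the \textit{margin}.

Let $0\le\chi_I\le1$ be smooth, supported in $I$, and equal to one at distance at least $r^{3/2}$ from its faces, with $|\nabla\chi_I|=O(r^{-3/2})$. Let $\zeta_r$ be smooth and 1-periodic, with $0\le\zeta_r\le1/2$ and $|\zeta_r'|\le1$, and equal to $\zeta$ outside the $r$-neighborhood of $\frac12\mathbb Z$. With independent copies $(\beta_I,\theta_I)$ of $(\beta,\theta)$, define
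\[
F_r(y)=F(y)+r^2+r^2\sum_I\chi_I(y)\,\zeta_r\big(r^{-2}\eta\,\beta_I\cdot y+\theta_I\big).
\]
For every realization, $\|F_r-F\|\le\eta+O(r^{1/2})$ and $\overline{\Omega_F}\subset\Omega_{F_r}$. The pair $(F_r,\eta')$ is admissible for small $r$.

An \textit{excursion} begins when a particle leaves $\Omega_F$ and ends when it returns. Suppose it begins at a point $y\in I$ outside the margin. In the coordinates $y+r^2\xi$, the function $r^{-2}F_r$ converges to the defining function of (\ref{eq_groove}), with
\begin{equation}\label{eq_phase}
p=\nabla F(y),\qquad\beta=\beta_I,\qquad\theta=\theta_I+r^{-2}\eta\,\beta_I\cdot y .
\end{equation}
The convergence is locally $C^1$ away from the edges. When time is also rescaled by $r^2$, the forces tend to zero.

\medskip
\textit{Step 2. Two copies in the same container.} Fix a test, an energy for which $F$ is nonfocal, and integers $n,L$. Draw $z\in X_F$ according to $\mu$. Run two copies of the system $(F_r,\eta')$ from $z$ during $[-L,n]$, with the same wall and independent noise.

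We compare them with two copies of the compound system $(F,\eta,\eta')$, which start from $z$, share the pair $(\beta_1,\theta_1)$ at their common first collision, and are otherwise independent. Apart from that first collision, the wall points hit by the compound copies are almost surely all distinct. To see this, condition on one entire copy, and on the other up to its arrival at some contact. By Lemma \ref{lem_compound}, the outgoing direction is absolutely continuous. Since $F$ is nonfocal, the next wall point has no atoms.

Now construct $F_r$ gradually, while running the first copy and then the second. When an excursion begins in a cube whose variables are not yet assigned, assign them by (\ref{eq_phase}), using the pair $(\beta,\theta)$ of the corresponding compound collision. Assign independent variables to any other cube when it is first needed, and to all remaining cubes at the end. A shift of a uniform phase is uniform. Hence this procedure gives $F_r$ the correct law, independently of $z$ and of the noise. Use the same noise variables for corresponding reflections in the two models.

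For each realization of the wall, $\mu$ is invariant. By the flux formula, the probability that an excursion begins in the margin during $[-L,n]$ is $O(r^{1/2})$. Along any sequence $r\to0$ for which these probabilities are summable, argue by induction on the excursions. Distinct limiting wall points eventually lie in distinct cubes. Each excursion converges to the compound passage by Step 1 and Lemmas \ref{lem_kernel}(i) and \ref{lem_compound}. The following flight converges by transversality. Consequently, with probability tending to one, both copies produce the same words $(\alpha_{-L},\dots,\alpha_n)$ as the compound copies.

Let $Q^r(w)$ be the probability of the word $w$ given $z$ and the wall $F_r$. Let $Q^{\eta'}(w)$ be its probability in the compound system given $(z,\beta_1,\theta_1)$. The latter is a function of $z$ and the variables defining the wall, by (\ref{eq_phase}). The convergence of two copies and of one copy gives, respectively,
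\[
\mathbb E[Q^r(w)^2]\to\mathbb E[Q^{\eta'}(w)^2],\qquad
\mathbb E[Q^r(w)Q^{\eta'}(w)]\to\mathbb E[Q^{\eta'}(w)^2].
\]
Therefore $Q^r\to Q^{\eta'}$ in $L^2$.

\medskip
\textit{Step 3. Conclusion.} As $\eta'\to0$, Proposition \ref{prop_basic} shows that $Q^{\eta'}$ converges to the law of the word in the system $(F,\eta)$ given $(z,\beta_1,\theta_1)$. Also $\mu(X_{F_r}\smallsetminus X_F)\to0$. Let $\mathbb E_{\mathrm{wall}}$ denote the average over $F_r$. By (\ref{eq_formula}),
\begin{equation}\label{eq_lim}
\limsup_{\eta'\to0}\ \limsup_{r\to0}\ \mathbb E_{\mathrm{wall}}\,D_n^{F_r,\eta'}(\mathcal G_L)
\le D_n^{F,\eta}\big(\mathcal G_L\vee\sigma(\beta_1,\theta_1)\big),
\end{equation}
where the superscripts indicate the system.

Let $L_0<L$, and enlarge the $\sigma$-algebra on the right by the whole path on $[-L,-L_0]$. If a collision occurs in this interval, then $(\beta_1,\theta_1)$ has already been used by time $-L_0$. On that event, the Markov property shows that the conditional law of the future word is its law given $\mathcal G_{L_0}$. So the right side of (\ref{eq_lim}) is at most
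\[
D_n^{F,\eta}(\mathcal G_{L_0})+\mu\{\text{no collision during a time }L-L_0\}.
\]
The last term tends to zero as $L\to\infty$, since $P\ne0$ almost everywhere.

Integrate with respect to $\gamma$, and sum over the finitely many terms of $S$. Choose $L_0$ large, then $L$ large, then $\eta'$ small, and then $r$ small. We obtain
\[
\mathbb E_{\mathrm{wall}}\,S(F_r,\eta')<S(F,\eta)+\epsilon .
\]
Some realization $F'$ of $F_r$ satisfies the same inequality. This proves Lemma \ref{lem_zoom}. \qed

\section{Index of Notation}

\noindent $\alpha_m$, $D_n$, $\Delta_n$, $\mathcal G_L$, $\mathcal H_L$ -- Coarse observations and prediction from them, \S\ref{ssec_pred}

\noindent $\mathcal E$, $M_F$, $X_F$, $\mu$ -- Phase spaces and microcanonical measure, \S\ref{ssec_model}

\noindent $\mathcal F$, $\Omega_F$ -- Defining functions and containers, \S\ref{ssec_model}

\noindent $(F,\eta)$, $Z_t$, $q$ -- Gas with a noisy wall, its state, and a contact, \S\ref{sec_elem}

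\noindent $\gamma$ -- Measure on energies, \S\ref{ssec_model}

\noindent $\mathbb K_{p,\eta}$, $\beta$, $\theta$, $\zeta$ -- Groove reflection law and its parameters, \S\ref{sec_groove}

\noindent $P$, $\phi$, $V$ -- Total momentum, pair potential, potential energy, \S\ref{ssec_model}

\begin{thebibliography}{99}

\bibitem{AS} F. Albertini and E. D. Sontag, \textit{Discrete-time transitivity and accessibility: analytic systems}, SIAM J. Control Optim. \textbf{31} (1993), 1599--1622.

\bibitem{ABS} O. Angel, K. Burdzy and S. Sheffield, \textit{Deterministic approximations of random reflectors}, Trans. Amer. Math. Soc. \textbf{365} (2013), 6367--6383.

\bibitem{BLPS} L. Bunimovich, C. Liverani, A. Pellegrinotti and Yu. Suhov, \textit{Ergodic systems of $n$ balls in a billiard table}, Comm. Math. Phys. \textbf{146} (1992), 357--396.

\bibitem{CF} J. Chaika and G. Forni, \textit{Weakly mixing polygonal billiards}, arXiv:2003.00890.

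\bibitem{CPSV} F. Comets, S. Popov, G. Sch\"utz and M. Vachkovskaia, \textit{Billiards in a general domain with random reflections}, Arch. Ration. Mech. Anal. \textbf{191} (2009), 497--537.

\bibitem{Don} V. Donnay, \textit{Non-ergodicity of two particles interacting via a smooth potential}, J. Stat. Phys. \textbf{96} (1999), 1021--1048.

\bibitem{DL} V. Donnay and C. Liverani, \textit{Potentials on the two-torus for which the Hamiltonian flow is ergodic}, Comm. Math. Phys. \textbf{135} (1991), 267--302.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet, \textit{Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures}, Comm. Math. Phys. \textbf{201} (1999), 657--697.

\bibitem{Fer} R. Feres, \textit{Random walks derived from billiards}, Math. Sci. Res. Inst. Publ. \textbf{54} (2007), 179--222.

\bibitem{GKI} S. Goldstein, C. Kipnis and N. Ianiro, \textit{Stationary states for a mechanical system with stochastic boundary conditions}, J. Stat. Phys. \textbf{41} (1985), 915--939.

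\bibitem{KMS} S. Kerckhoff, H. Masur and J. Smillie, \textit{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986), 293--311.

\bibitem{Laz} V. F. Lazutkin, \textit{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. \textbf{7} (1973), 185--214.

\bibitem{MM} L. Markus and K. R. Meyer, \textit{Generic Hamiltonian dynamical systems are neither integrable nor ergodic}, Mem. Amer. Math. Soc. \textbf{144} (1974).

\bibitem{MT} S. P. Meyn and R. L. Tweedie, \textit{Markov Chains and Stochastic Stability}, Springer, 1993.

\bibitem{Orn} D. S. Ornstein, \textit{Ergodic Theory, Randomness, and Dynamical Systems}, Yale University Press, 1974.

\bibitem{OU} J. C. Oxtoby and S. M. Ulam, \textit{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. \textbf{42} (1941), 874--920.

\bibitem{Pla} A. Plakhov, \textit{Exterior Billiards: Systems with Impacts Outside Bounded Domains}, Springer, 2012.

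\bibitem{RKT} V. Rom-Kedar and D. Turaev, \textit{Stable motions of high energy particles interacting via a repelling potential}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem{Rud} P. Rudzis, \textit{Rough collisions}, arXiv:2203.09102.

\bibitem{Rud2} P. Rudzis, \textit{Semi-deterministic processes with applications in random billiards}, arXiv:2401.00378.

\bibitem{SimBox} N. Sim\'anyi, \textit{Ergodicity of hard spheres in a box}, arXiv:math/9703213.

\bibitem{SimSurvey} N. Sim\'anyi, \textit{Further developments of Sinai's ideas: the Boltzmann--Sinai hypothesis}, arXiv:1512.08272.

\bibitem{Tro} S. Troubetzkoy, \textit{Approximation and billiards}, arXiv:math/0611599.

\end{thebibliography}

\end{document}
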